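\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{\overline{\Omega}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\io}{\int_\Omega}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\tm}{T_{max}}

\begin{document}
\title{The critical mass for finite-time blow-up in a doubly degenerate Keller--Segel system with signal production}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

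\begin{abstract}
\noindent
We study the no-flux problem for
\[
u_t=\na\cdot(uv\na u)-\na\cdot(u^2v\na v),\qquad v_t=\Delta v+u-v
\]
in a smoothly bounded planar domain. Let $m_0=4\pi$, or $m_0=8\pi$ for radial solutions in a disk. Black and Li constructed global generalized energy solutions for masses below $m_0$ and asked whether this bound is sharp. We prove that all data of mass $m$ admit such a solution if and only if $m\le m_0$. For $m\le m_0$ there are global weak solutions which are continuous up to $t=0$, even if the data vanish on open sets. For every $m>m_0$ there are smooth positive data whose solution blows up in finite time, and for which no global generalized energy solution exists. The main tool is a logarithmic energy-dissipation inequality which needs no symmetry. It also yields finite-time blow-up for every mass above $4\pi$ in the classical fully parabolic Keller--Segel system, whose solutions we show to be global at the critical mass.
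\end{abstract}

\section{Introduction}

Bacteria on poor substrates slow down where either cells or nutrients are scarce. This observation led to the models of \cite{kawasaki,plaza}, in which the diffusivity is the product of two unknowns and which can stabilize toward a large variety of patterns \cite{win2021}. Black and Li \cite{BL} combined this motility law with the signal production mechanism of Keller and Segel \cite{KS} and considered
\begin{equation}\label{0}
\left\{\begin{array}{ll}
u_t=\na\cdot(uv\na u)-\na\cdot(u^2v\na v), & x\in\Om,\ t>0,\\[1mm]
v_t=\Delta v+u-v, & x\in\Om,\ t>0,\\[1mm]
(uv\na u-u^2v\na v)\cdot\nu=\na v\cdot\nu=0,\quad & x\in\pO,\ t>0,\\[1mm]
u(x,0)=u_0(x),\quad v(x,0)=v_0(x), & x\in\Om,
\end{array}\right.
\end{equation}
in a bounded domain $\Om\subset\R^2$ with smooth boundary, where
\begin{equation}\label{init}
u_0,v_0\in W^{1,\infty}(\Om)\ \mbox{ are nonnegative and }\ u_0\not\equiv0 .
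\end{equation}
Throughout this paper we work in one of two settings:
\begin{itemize}
\item[(i)] $\Om$ is arbitrary, and $m_0:=4\pi$;
\item[(ii)] $\Om=B_R(0)$, all data and solutions are radially symmetric, and $m_0:=8\pi$.
\end{itemize}
By \cite[Theorem 1.1]{BL}, problem \eqref{0} has a global generalized energy solution whenever $\io u_0<m_0$. Its first component is continuous for $t>0$ and attains $u_0$ in $L^1(\Om)$. Whether the bound $m_0$ is sharp is posed there as an open question.

The natural point of comparison is the classical system
\begin{equation}\label{KS}
u_t=\Delta u-\na\cdot(u\na v),\qquad v_t=\Delta v+u-v,\qquad \partial_\nu u|_{\pO}=\partial_\nu v|_{\pO}=0,
\end{equation}
which has the same Lyapunov functional. Its solutions are global and bounded if $\io u_0<m_0$ \cite{NSY}. In setting (ii), finite-time blow-up occurs above $8\pi$ \cite{HV,MW}. In setting (i), the unbounded solutions of \cite{HW} have masses in $(4\pi,\infty)\setminus4\pi\mathbb N$, and that argument does not decide whether they exist globally; this has been decided for the parabolic-elliptic variant \cite{nagai}. Global existence at the critical mass was recently proved in the whole plane \cite{hosono}, while the case of bounded domains is recorded as open in \cite{hosono,DWZ}. For quasilinear systems, the blow-up results of \cite{CS,CF} concern radial solutions and supercritical ratios of sensitivity to diffusivity, whereas this ratio is critical in \eqref{0}.

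Our first theorem includes the critical mass and removes the loss of regularity at $t=0$.

\begin{theo}\label{theoA}
Assume \eqref{init} and $\io u_0\le m_0$. Then there exist nonnegative functions
\[
\left\{\begin{array}{l}
u\in C^0(\bom\times[0,\infty))\cap L^2_{loc}((0,\infty);W^{1,2}(\Om)),\\[1mm]
v\in C^0(\bom\times[0,\infty))\cap C^{2,1}(\bom\times(0,\infty))\cap L^\infty_{loc}([0,\infty);W^{1,\infty}(\Om))
\end{array}\right.
\]
with $(u,v)(\cdot,0)=(u_0,v_0)$, $v>0$ for $t>0$ and $\sqrt v\,\na u\in L^2_{loc}(\bom\times[0,\infty))$, such that $v$ solves its boundary value problem classically and
\begin{equation}\label{weak}
\int_0^\infty\!\!\io u\vp_t+\io u_0\vp(\cdot,0)=\int_0^\infty\!\!\io(uv\na u-u^2v\na v)\cdot\na\vp
\end{equation}
for all $\vp\in C_0^\infty(\bom\times[0,\infty))$. The pair $(u,v)$ is a global generalized energy solution in the sense of Definition~\ref{def}. If $\io u_0<m_0$, then $u$, $v$ and $\na v$ are bounded in $\Om\times(0,\infty)$.
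\end{theo}

The mass condition cannot be relaxed in any domain, even within the generalized solution class.

\begin{theo}\label{theoB}
For all $m>m_0$ and $T>0$ there exist positive $u_0,v_0\in C^\infty(\bom)$ with $\io u_0=m$ such that \eqref{0} has no generalized energy solution in $(0,T)$. The classical solution with these data has a maximal existence time $\tm<T$, and
\[
\limsup_{t\nearrow\tm}\|u(\cdot,t)\|_{L^\infty(\Om)}=\infty .
\]
\end{theo}

The same methods give the corresponding dichotomy for the classical system.

\begin{theo}\label{theoC}
If \eqref{init} holds and $\io u_0\le m_0$, then the classical solution of \eqref{KS} is global. For all $m>m_0$ and $T>0$ there are smooth positive data with $\io u_0=m$ whose solution of \eqref{KS} blows up before time $T$.
\end{theo}

\noindent{\bf Remark.} \textbf{(a)} Proposition~\ref{crit} gives a blow-up criterion in terms of the initial energy, together with a bound for the life span.

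\textbf{(b)} The new parts of Theorem~\ref{theoC} are the case $\io u_0=m_0$ and the blow-up statement in setting (i).

\textbf{(c)} We do not decide whether solutions of mass exactly $m_0$ remain bounded as $t\to\infty$, and we do not claim uniqueness for data with zeros.

\medskip
\noindent{\bf Main ideas.}\quad
We follow Winkler's strategy \cite{win2013} of proving blow-up by bounding the negative energy $-\F$ by a sublinear function of its dissipation $\D$. For radial functions in the plane this was carried out in \cite{MW}, and logarithmic estimates for radial chemotaxis systems in critical dimensions were recently obtained by Mao, Liu and Li \cite{MLL}. Proposition~\ref{main} shows that $-\F\le C\ln(2+\D)$ without any symmetry, provided that the aggregated part of $u$ has mass at most slightly above $4\pi$. Its proof locates a single aggregate at the boundary, controls $u$ elsewhere by an $\eps$-regularity estimate, and uses a Pohozaev identity to show that the mass within distance $r$ of the aggregate exceeds $m_0$ by at most $C(1+\D)\sqrt r$. Boundary reflection, symmetrization and small-mass regularity are familiar from the analysis of chemotactic collapse \cite{NSS,SS}; here they are applied to a fixed pair of functions.

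The second ingredient is Lemma~\ref{pers}, which says that the non-aggregated part of the population disappears only slowly. It combines the renormalizations of \cite{BL} with a cut-off in the value of $v$. This lemma provides the hypothesis of Proposition~\ref{main} for arbitrarily large total mass, and at the critical mass it prevents the entire population from aggregating in finite time. Continuity at $t=0$ follows from a Moser iteration which requires no lower bound for $uv$ (Lemma~\ref{layer}).

\section{Local solutions and the solution concept}

We write $\|\cdot\|_q$ for the norm of $L^q(\Om)$ and $m:=\io u_0$. The letters $C$ and $c$ denote positive constants which may change from line to line. Let
\[
\F(u,v):=\io u\ln u-\io uv+\frac12\io(|\na v|^2+v^2),\qquad
g:=\na u-u\na v,\qquad \D:=\io v_t^2+\io v|g|^2 .
\]
For $\lambda>1$ put $f_\lambda(s):=(1+s)^{-\lambda}$ and $\Phi_\lambda(s):=\int_0^s\sigma^2f_\lambda''(\sigma)\,d\sigma$; both functions are bounded. For $T=\infty$ the following is \cite[Definition 6.1]{BL}.

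\begin{defi}\label{def}
Let $T\in(0,\infty]$. A pair of nonnegative functions
\[
u\in L^\infty_{loc}([0,T);L^1(\Om))\cap L^2_{loc}((0,T);W^{1,2}(\Om)),\qquad v\in L^2_{loc}([0,T);W^{1,2}(\Om))
\]
is a {\em generalized energy solution} of \eqref{0} in $(0,T)$ if the following holds for every $\lambda>1$.
\begin{itemize}
\item The functions $uv$, $uvf_\lambda'(u)\na u$, $uvf_\lambda''(u)|\na u|^2$, $v_t^2$ and $v|g|^2$ lie in $L^1_{loc}(\bom\times[0,T))$.
\item The function $v$ solves its initial-boundary value problem weakly, and $v(\cdot,t)\to v_0$ in $L^q(\Om)$ as $t\searrow0$ for all $q<\infty$.
\item For a.e.\ $t\in(0,T)$ we have $\io u(\cdot,t)=m$ and
\begin{equation}\label{energy}
\F(u(\cdot,t),v(\cdot,t))+\int_0^t\D\le\F(u_0,v_0).
\end{equation}
\item For all nonnegative $\vp\in C_0^\infty(\bom\times[0,T))$, with double integrals taken over $\Om\times(0,T)$,
\begin{align}
-\iint f_\lambda(u)\vp_t-\io f_\lambda(u_0)\vp(\cdot,0)
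\le{}&-\iint uvf_\lambda''(u)|\na u|^2\vp-\iint uvf_\lambda'(u)\na u\cdot\na\vp\nonumber\\
&-\iint\Phi_\lambda(u)\big(vv_t-uv+v^2+|\na v|^2\big)\vp\nonumber\\
&+\iint\big(u^2f_\lambda'(u)-\Phi_\lambda(u)\big)v\na v\cdot\na\vp .\label{renorm}
\end{align}
\end{itemize}
\end{defi}

The local theory for positive data rests on \cite{amann}. We quote it from \cite[Lemmas 2.1, 3.1 and 6.2]{BL}.

\begin{lem}\label{loc}
If $u_0,v_0\in W^{1,\infty}(\Om)$ are positive in $\bom$, then \eqref{0} has a unique positive classical solution on a maximal interval $[0,\tm)$. It is continuous up to $t=0$, and radial if the data are. If $\tm<\infty$, then $\limsup_{t\nearrow\tm}\|u(\cdot,t)\|_\infty=\infty$. It is a generalized energy solution in $(0,\tm)$, with equality in \eqref{energy} for all $t$ and in \eqref{renorm}.
\end{lem}

We shall need some properties of the signal. The last one is a truncation estimate in the style of \cite{BG}.

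\begin{lem}\label{signal}
Let $(u,v)$ be a generalized energy solution in $(0,T)$. Then $v\ge e^{-t}\inf v_0$, and $v$ is locally bounded in $\bom\times(0,T)$. For a.e.\ $t$ we have $v(\cdot,t)\in W^{2,2}(\Om)$, $\partial_\nu v=0$ and $v_t=\Delta v-v+u$, and for all nonnegative $\theta\in(L^1\cap L^\infty)((0,\infty))$,
\begin{equation}\label{trunc}
\io\theta(v)|\na v|^2\le\big(m+\|v_t\|_1\big)\int_0^\infty\theta .
\end{equation}
\end{lem}
\begin{proof}
For a.e.\ $t$ both $u$ and $v_t$ lie in $L^2(\Om)$, so elliptic regularity gives the assertion on $W^{2,2}(\Om)$. The lower bound follows by testing with $(e^{-t}\inf v_0-v)_+$. Since $\|u\|_3^3\le C\|u\|_{W^{1,2}}^2\|u\|_1$, we have $u\in L^3_{loc}(\bom\times(0,T))$. Local boundedness of $v$ now follows from Duhamel's formula and the estimate $\|e^{\sigma\Delta}\phi\|_\infty\le C(1+\sigma^{-1/3})\|\phi\|_3$. Finally, with $\Theta(s):=\int_0^s\theta$ we have $\io\theta(v)|\na v|^2=\io\Theta(v)(u-v-v_t)$, which implies \eqref{trunc}.
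\end{proof}

\section{The Green function and a reduced energy}

Let $\G$ be the inverse of $-\Delta+1$ under Neumann conditions, let $G(x,y)\ge0$ be its symmetric kernel, and let $d(y):=\operatorname{dist}(y,\pO)$. We identify $\R^2$ with $\mathbb C$.

Every boundary point has a neighborhood in $\bom$ which is mapped by a conformal diffeomorphism onto $\{|z|<4,\ \operatorname{Im}z\ge0\}$, with $\pO$ corresponding to the real axis. As the imaginary part of this map one can take a local positive harmonic function vanishing on $\pO$, whose gradient is nonzero there by Hopf's lemma. Finitely many such charts, composed with real translations, provide for each $x_0\in\pO$ a conformal map
\[
Z:U\to\{|z|<1,\ \operatorname{Im}z\ge0\},\qquad Z(x_0)=0,
\]
defined on a neighborhood $U$ of $x_0$ in $\bom$. Uniformly in $x_0$, the maps $Z$ and $Z^{-1}$ are Lipschitz and bounded in $C^2$, and $\{|Z|\le\frac34\}$ has positive distance from $\bom\setminus U$. For these charts we set
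\[
\Gamma(z,w):=-\tfrac1{2\pi}\big(\ln|z-w|+\ln|z-\bar w|\big).
\]
In setting (i) a {\em center} is any $x_0\in\pO$, equipped with these $U$, $Z$ and $\Gamma$. In setting (ii) the only center is $x_0=0$, with $U:=B_{R/2}(0)$, $Z(x):=2x/R$ and $\Gamma(z,w):=-\frac1{2\pi}\ln|z-w|$.

The following representation is well known (cf.\ \cite{NSS,SS}).

\begin{lem}\label{green}
In each of the above charts,
\begin{equation}\label{rep}
G(x,y)=\Gamma(Z(x),Z(y))+Q(x,y),\qquad |Q|+|\na_xQ|\le C(\Om)\quad\mbox{in }U\times U .
\end{equation}
Moreover, for all distinct $x,y\in\Om$,
\begin{equation}\label{Gbd}
G(x,y)\le\frac1{2\pi}\ln\frac1{|x-y|}+\frac1{2\pi}\ln\frac1{|x-y|+d(y)}+C,\qquad |\na_xG(x,y)|\le\frac C{|x-y|}.
\end{equation}
\end{lem}
\begin{proof}
Since $\G$ maps $L^{3/2}(\Om)$ into $L^\infty(\Om)$, duality shows that $\|G(\cdot,y)\|_3\le C$. By conformal invariance, $\Delta_xQ=G(\cdot,y)$ in the larger chart from which $U$ was cut, and $\partial_\nu Q=0$ on its part of $\pO$. As $Q(\cdot,y)$ is also bounded in $L^3$ there, local $W^{2,3}$ estimates give \eqref{rep}. The same reasoning bounds $G+\frac1{2\pi}\ln|x-y|$ and its gradient near interior points, and it bounds $G$ and $\na_xG$ away from the diagonal. Now \eqref{Gbd} follows because $|Z(x)-\overline{Z(y)}|\ge c(|x-y|+d(y))$ in boundary charts.
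\end{proof}

For nonnegative $\phi\in L^2(\Om)$ we define
\[
\Hc(\phi):=\io\phi\ln_+\phi,\qquad E(\phi):=\Hc(\phi)-\frac12\io\phi\,\G\phi .
\]
Completing the square gives
\begin{equation}\label{FE}
\F(u,v)\ge E(u)+\frac12\|v-\G u\|_{W^{1,2}(\Om)}^2-|\Om|,\qquad \F(u,\G u)\le E(u).
\end{equation}
We will repeatedly use Young's inequality in the form
\begin{equation}\label{young}
ab\le a\ln_+a+e^b\qquad(a\ge0,\ b\in\R).
\end{equation}
By \eqref{Gbd}, the integral $\io e^{\pi G(x,y)}dy$ is bounded, so \eqref{young} yields
\begin{equation}\label{Vsup}
\|\G\phi\|_\infty\le C(1+\Hc(\phi)).
\end{equation}

The next lemma is the dual form of the sharp Moser--Trudinger inequality.

\begin{lem}\label{HLS}
There is $C=C(\Om)$ such that every nonnegative $\phi\in L^2(\Om)$, radial in setting (ii), with $\mu:=\io\phi\le m_0$ satisfies
\[
\frac12\io\phi\,\G\phi\le\frac\mu{m_0}\Hc(\phi)+C .
\]
In particular, $E(\phi)\ge-C$.
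\end{lem}
\begin{proof}
If $\|\na\psi\|_2\le1$, then $\io e^{2\pi\psi^2}\le C$ when $\io\psi=0$ \cite[Proposition 2.3]{CY}, and $\io e^{4\pi\psi^2}\le C$ when $\psi\in W^{1,2}_0(\Om)$ \cite{moser}. In setting (i) we subtract from $\psi$ its mean. In setting (ii) we subtract its boundary value, which is controlled by $\|\psi\|_{W^{1,1}}$. In both cases we obtain
\[
\ln\io e^\psi\le\frac1{2m_0}\io|\na\psi|^2+C\|\psi\|_{W^{1,1}(\Om)}+C .
\]
Let $\mu>0$ and $\psi:=\frac{m_0}\mu\G\phi$, so that $\|\psi\|_{W^{1,1}}\le C$ by \eqref{Gbd}. With $P:=\io\phi\,\G\phi\ge\|\na\G\phi\|_2^2$, Jensen's inequality gives
\[
\frac{m_0}\mu P=\io\phi\psi\le\io\phi\ln\frac\phi\mu+\mu\ln\io e^\psi\le\Hc(\phi)+\frac{m_0}{2\mu}P+C .\qedhere
\]
\end{proof}

\section{Persistence of the non-aggregated population}

For $\eta\in(0,1]$ we introduce the increasing concave function
\[
\beta_\eta(s):=1-(1+s/\eta)^{-2},\qquad s\ge0 .
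\]
Then $\beta_1=1-f_2$, and
\begin{equation}\label{beta}
0\le\beta_\eta\le1,\qquad s\beta_\eta'(s)\le2,\qquad s^3|\beta_\eta''(s)|\le6\eta,\qquad \beta_1(s)\le\beta_\eta(s)\le\tfrac2\eta\min\{s,1\}.
\end{equation}

\begin{lem}\label{pers}
There is $C=C(\Om,m)$ with the following property. Let either $(u,v)$ be a solution from Lemma~\ref{loc} and $\eta\in(0,1]$, or let $(u,v)$ be a generalized energy solution and $\eta=1$. Then for all $k\ge3$ and a.e.\ $t$,
\[
\io\beta_\eta(u(\cdot,t))\ge\io\beta_\eta(u_0)-\frac{\|v_0\|_1}k-C\Big(\frac1{\sqrt{\ln k}}+\eta k^4\Big)\int_0^t\big(1+\D^{3/4}\big).
\]
\end{lem}
\begin{proof}
Write $\beta=\beta_\eta$. Let $\chi(s):=1$ on $[0,k]$, $\chi(s):=2-\frac{\ln s}{\ln k}$ on $[k,k^2]$, and $\chi(s):=0$ for $s\ge k^2$. Then
\begin{equation}\label{chi}
|\chi'|\le\frac1{k\ln k},\qquad\int_0^\infty s\chi'(s)^2ds=\frac1{\ln k},\qquad\int_0^\infty s\chi(s)\,ds\le k^4 .
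\end{equation}
We claim that $Y(t):=\io\beta(u)\chi(v)$ satisfies, in the sense of distributions,
\begin{equation}\label{Y}
Y'\ge\io\beta(u)\chi'(v)v_t-\io uv\beta''(u)\chi(v)\,g\cdot\na u-\io uv\beta'(u)\chi'(v)\,g\cdot\na v .
\end{equation}
For classical solutions this holds with equality, because $u_t=\na\cdot(uvg)$.

For generalized solutions we take $\lambda=2$ in \eqref{renorm} and let $\vp$ vanish near $t=0$. By Lemma~\ref{signal}, the terms containing $\Phi_2$ add up to
\[
-\iint\Phi_2(u)\na\cdot(\vp v\na v)=\iint u^2vf_2''(u)\vp\,\na u\cdot\na v .
\]
Hence \eqref{renorm} becomes
\[
-\iint\beta(u)\vp_t\ge-\iint uv\,g\cdot\big(\beta''(u)\vp\na u+\beta'(u)\na\vp\big).
\]
Since $v$ is locally bounded, $uv\beta'(u)g$ is locally in $L^2$ and $uv\beta''(u)g\cdot\na u$ is locally in $L^1$ on $\bom\times(0,T)$. By mollification, the inequality therefore extends to bounded nonnegative $\vp\in W^{1,2}(\Om\times(0,T))$ with compact support in time. The choice $\vp=\zeta(t)\chi(v)$ with $0\le\zeta\in C_0^\infty((0,T))$ gives \eqref{Y}.

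Now $\beta''\le0$ and $g\cdot\na u=|g|^2+ug\cdot\na v\ge-\frac14u^2|\na v|^2$. Using \eqref{beta}, and then \eqref{trunc}, \eqref{chi} and $\|v_t\|_1\le C\D^{1/2}$, we obtain
\begin{align*}
Y'&\ge-\frac{\|v_t\|_1}{k\ln k}-\frac{3\eta}2\io v\chi(v)|\na v|^2-2\Big(\io v\chi'(v)^2|\na v|^2\Big)^{1/2}\D^{1/2}\\
&\ge-C\Big(\frac1{\sqrt{\ln k}}+\eta k^4\Big)\big(1+\D^{3/4}\big).
\end{align*}
Moreover,
\[
\io\beta(u)-\frac{\|v\|_1}k\le Y\le\io\beta(u),
\]
and $\|v(\cdot,t)\|_1\to\|v_0\|_1$ as $t\searrow0$. It remains to note that $\operatorname{ess\,liminf}_{t\searrow0}\io\beta(u)\ge\io\beta(u_0)$. For classical solutions this is clear. Otherwise it follows from \eqref{renorm} with $\vp$ depending on $t$ only, since the first term on the right is nonpositive and the remaining integrands are integrable up to $t=0$.
\end{proof}

\section{A priori estimates up to the critical mass}

In this section we assume \eqref{init} and $m\le m_0$. For $\eps\in(0,1)$ let $(u_\eps,v_\eps)$ be the solution from Lemma~\ref{loc} with data
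\[
u_{0\eps}:=\frac m{m+\eps|\Om|}(u_0+\eps),\qquad v_{0\eps}:=v_0+\eps .
\]
Then $\io u_{0\eps}=m$, and these data converge to $(u_0,v_0)$ in $W^{1,\infty}(\Om)$. All constants below are independent of $\eps$, and we drop this index in the proofs. We begin with an estimate near $t=0$ which does not use the mass condition.

\begin{lem}\label{layer}
For each $\delta\in(0,\frac14)$ there is $\tau(\delta)\in(0,1)$ such that $T_{max,\eps}>\tau(\delta)$ and $|u_\eps-u_{0\eps}|\le4\delta$ in $\Om\times[0,\tau(\delta)]$.
\end{lem}
\begin{proof}
Let $\omega:=u-u_{0\eps}$, and let $T<\min\{1,\tm\}$ be such that $|\omega|\le1$ for $t\le T$. Heat semigroup estimates then bound $v$ in $W^{1,\infty}(\Om)$ on $[0,T]$. With $a:=uv$ and $b:=\na u_{0\eps}-u\na v$ we thus have
\[
\omega_t=\na\cdot\big(a(\na\omega+b)\big),\qquad a+|b|\le C,\qquad|\na a|\le C(1+|\na\omega|).
\]
For $p\ge2$ put $\Psi(s):=(s^2+\delta^2)^{p/2}$, $y:=(\omega^2+\delta^2)^{1/2}$, $z:=y^{p/2}$ and $I:=\io a\Psi''(\omega)|\na\omega|^2$. In what follows, constants may depend on $\delta$ but not on $p$ or $T$. Since $\delta^2\le y^2\le2$ and $\Psi''(\omega)=py^{p-2}+p(p-2)y^{p-4}\omega^2$, we have
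\[
z^2\le\Psi''(\omega)\le Cp^2z^2,\qquad|\na z|^2\le\Psi''(\omega)|\na\omega|^2 .
\]
Testing with $\Psi'(\omega)$ therefore gives
\begin{equation}\label{mos1}
\frac d{dt}\io z^2+\frac12I\le Cp^2\io az^2,
\end{equation}
and the product rule gives $\io|\na(a^2z)|^2\le CI+C\io z^2$.

Distinguishing the cases $a\le p^{-2}$ and $a>p^{-2}$, we see that $p^2az^2\le z^2+p^8(a^2z)^2$. We apply the Nash inequality
\[
\|\phi\|_2^2\le\sigma\|\na\phi\|_2^2+C\sigma^{-1}\|\phi\|_1^2,\qquad\sigma\in(0,1],
\]
to $\phi=a^2z$, with $\sigma$ a small multiple of $p^{-8}$. Then \eqref{mos1} turns into
\[
\frac d{dt}\io y^p\le C\io y^p+Cp^{16}\Big(\io y^{p/2}\Big)^2 .
\]
Let $M_p:=\sup_{t\le T}(|\Om|^{-1}\io y^p)^{1/p}\ge\delta$. As $y(\cdot,0)=\delta$ and $T<1$, Gronwall's lemma yields $M_p^p\le c_1p^{16}M_{p/2}^p$ with some $c_1=c_1(\delta)\ge1$. Choose $j_0=j_0(\delta)\ge1$ with $\prod_{j>j_0}(c_12^{16j})^{2^{-j}}\le2$, and set $p_0:=2^{j_0}$. Iteration shows that $\sup y\le2M_{p_0}$.

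On the other hand, \eqref{mos1} implies $M_{p_0}\le\delta e^{Cp_0T}$, which is at most $2\delta$ if $T\le\tau(\delta)$ with suitably small $\tau(\delta)$. For such $T$ we conclude that $|\omega|\le4\delta<1$. The claim follows by continuity and the extensibility criterion.
\end{proof}

Next we use Lemma~\ref{pers} to recover coercivity of the energy at the critical mass.

\begin{lem}\label{entropy}
We have $\int_0^{T_{max,\eps}}\D\le C$. For each $T>0$ there is $C(T)$ such that
\[
\Hc(u_\eps(\cdot,t))+\|v_\eps(\cdot,t)\|_{W^{1,2}(\Om)}\le C(T)\qquad\mbox{for all }t<\min\{T,T_{max,\eps}\}.
\]
If $m<m_0$, then $C(T)$ can be chosen independent of $T$.
\end{lem}
\begin{proof}
By \eqref{energy}, \eqref{FE} and Lemma~\ref{HLS}, the quantities $\int_0^t\D$, $E(u)$ and $\|v-\G u\|_{W^{1,2}}$ are bounded. Since $\|\G u\|_{W^{1,2}}^2=\io u\,\G u\le C(1+\Hc(u))$, it suffices to bound $\Hc(u)$. If $m<m_0$, this is immediate from Lemma~\ref{HLS}.

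Let $m=m_0$. There is $c_1>0$ such that $\io\beta_\eta(u_{0\eps})\ge\io\beta_1(u_{0\eps})\ge2c_1$ for all $\eps$ and $\eta$. Also, $\int_0^t(1+\D^{3/4})\le2T+C$ for $t<\min\{T,\tm\}$. In Lemma~\ref{pers} we first take $k$ large and then $\eta$ small, both depending on $T$, and obtain $\io\beta_\eta(u)\ge c_1$. By \eqref{beta}, therefore,
\begin{equation}\label{diffuse}
\io\min\{u,1\}\ge c_2:=\frac{c_1\eta}2 .
\end{equation}
So $\phi:=(u-1)_+$ has mass at most $m_0-c_2$. Since $\G(u-\phi)\le1$, Lemma~\ref{HLS} yields
\[
\frac12\io u\,\G u\le\frac12\io\phi\,\G\phi+m\le\Big(1-\frac{c_2}{m_0}\Big)\Hc(u)+C .
\]
Hence $\frac{c_2}{m_0}\Hc(u)\le E(u)+C\le C$.
\end{proof}

Positivity of the Neumann heat kernel and conservation of mass imply (\cite[Lemma 4.1]{BL}) that for each $\tau>0$,
\begin{equation}\label{vlow}
v_\eps\ge c(\tau)>0\qquad\mbox{in }\Om\times[\tau,T_{max,\eps}).
\end{equation}
This allows us to turn the above bounds into pointwise estimates.

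\begin{lem}\label{bounded}
We have $T_{max,\eps}=\infty$, and $\|u_\eps(\cdot,t)\|_\infty+\|v_\eps(\cdot,t)\|_{W^{1,\infty}(\Om)}\le C(T)$ for all $t<T$. If $m<m_0$, then $C(T)$ can be chosen independent of $T$.
\end{lem}
\begin{proof}
Lemma~\ref{layer} covers $[0,\tau]$ with $\tau:=\tau(\frac18)$, so let $\tau\le t<\min\{T,\tm\}$. Constants depend on $T$ only through Lemma~\ref{entropy}. By that lemma and Trudinger's inequality, $e^v$ is bounded in $L^q(\Om)$ for every $q<\infty$.

For $p\ge2$ put $w:=ue^{-v}$, $z:=w^{(p+1)/2}$ and $Y:=\io e^vw^p\ge\io w^p$. Since $u_t=\na\cdot(uve^v\na w)$,
\[
Y'=-p(p-1)\io ve^{2v}w^{p-1}|\na w|^2-(p-1)\io e^vw^pv_t .
\]
Let $s:=\frac{2p}{p-1}$ and $r:=\frac{2p}{p+1}$, so that $r(1-\frac1s)=1$. By \eqref{vlow} and H\"older's inequality,
\[
Y'+c_1\|\na z\|_2^2\le C\|v_t\|_2\|e^v\|_{2p}\|w^p\|_s
\]
with some $c_1>0$, and the Gagliardo--Nirenberg inequality gives
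\[
\|w^p\|_s=\|z\|_{rs}^r\le C\|\na z\|_2Y^{1/s}+CY .
\]
Because $\io w\le m$ and $r<2$, we also have
\[
2Y\le2\|e^v\|_2\|z\|_{2r}^r\le C(1+\|\na z\|_2)^r\le\frac{c_1}2\|\na z\|_2^2+C .
\]
As $s>2$, Young's inequality now leads to
\[
Y'+Y\le C\|v_t\|_2^2(1+Y)+C .
\]
The time integral of $\|v_t\|_2^2$ is bounded, and hence so is $Y$. Thus $u=we^v$ is bounded in every $L^q(\Om)$ with $q<\infty$, and semigroup estimates bound $v$ in $W^{1,\infty}(\Om)$.

We finally use \cite[Lemma A.1]{TW}. It bounds a nonnegative solution of the Neumann problem for $u_t=\na\cdot(D(x,t,u)\na u)+\na\cdot F$, with $D(x,t,s)\ge cs$ and $F\cdot\nu=0$, in terms of its initial maximum and of $\sup_t(\|u\|_q+\|F\|_q)$ for a sufficiently large $q$. With $D=vs$ and $F=-u^2v\na v$ we obtain the bound for $\|u\|_\infty$, and Lemma~\ref{loc} gives $\tm=\infty$.
\end{proof}

\section{Construction of limit functions}

Since the estimates above hold up to $t=0$, weak convergence of the gradients suffices for the passage to the limit.

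\begin{proof}[Proof of Theorem~\ref{theoA}]
Let $0<\tau<T$. By \eqref{vlow} and Lemma~\ref{bounded}, the first equation is of porous medium type on $\Om\times(\frac\tau2,T)$, with $v_\eps$ between two positive constants and with bounded $u_\eps$ and $\na v_\eps$. The H\"older estimates of \cite[Theorem 1.3]{PV} and Schauder theory therefore bound $u_\eps$ in $C^{\theta,\theta/2}(\bom\times[\tau,T])$ and $v_\eps$ in $C^{2+\theta,1+\theta/2}(\bom\times[\tau,T])$ for some $\theta\in(0,1)$, exactly as in \cite[Lemma 4.7]{BL}.

Together with Lemma~\ref{layer}, this makes $(u_\eps)$ equicontinuous on $\bom\times[0,T]$. The same is true of $(v_\eps)$, because $\na v_\eps$ is bounded and $v_{\eps t}$ is bounded in $L^2(\Om\times(0,T))$. By Lemmas~\ref{entropy} and \ref{bounded}, also
\[
\sqrt{v_\eps}\na u_\eps=\sqrt{v_\eps}(\na u_\eps-u_\eps\na v_\eps)+u_\eps\sqrt{v_\eps}\na v_\eps
\]
is bounded in $L^2(\Om\times(0,T))$. Hence, along a sequence $\eps\searrow0$ and for all $0<\tau<T$,
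\[
\begin{array}{ll}
(u_\eps,v_\eps)\to(u,v)&\mbox{uniformly in }\bom\times[0,T],\\[1mm]
v_\eps\to v&\mbox{in }C^{2,1}(\bom\times[\tau,T]),\\[1mm]
\na v_\eps\to\na v,\quad v_{\eps t}\rightharpoonup v_t&\mbox{in }L^2(\Om\times(0,T)),\\[1mm]
\na u_\eps\rightharpoonup\na u&\mbox{in }L^2(\Om\times(\tau,T)),\\[1mm]
\sqrt{v_\eps}\na u_\eps\rightharpoonup\sqrt v\na u\qquad&\mbox{in }L^2(\Om\times(0,T)).
\end{array}
\]
Here the last limit is identified on each $\Om\times(\tau,T)$. These convergences give the asserted regularity and bounds, the equation for $v$, conservation of mass, \eqref{weak}, and radial symmetry in setting (ii).

The energies converge at $t=0$ and at each $t>0$, so \eqref{energy} follows from weak lower semicontinuity. In the equality version of \eqref{renorm} all terms converge, except possibly $\iint u_\eps v_\eps f_\lambda''(u_\eps)|\na u_\eps|^2\vp$. This integral is lower semicontinuous along our sequence, since $(u_\eps f_\lambda''(u_\eps)\vp)^{1/2}$ converges uniformly. Thus \eqref{renorm} holds for $(u,v)$.
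\end{proof}

\section{A logarithmic energy-dissipation inequality}

This section concerns functions of $x$ alone. Its goal is the following estimate.

\begin{prop}\label{main}
There is $\delta_0=\delta_0(\Om)\in(0,1)$ such that for all $m,L>0$ one can find $C=C(\Om,m,L)$ with the following property. Let $u\in W^{1,2}(\Om)$ be nonnegative with $\io u=m$, and let $v\in W^{2,2}(\Om)$ satisfy $\partial_\nu v=0$. Assume that
\begin{equation}\label{hyp}
\io(u-L)_+\le4\pi+\delta_0\ \mbox{ in setting (i)},\qquad u\mbox{ is radial in setting (ii)}.
\end{equation}
Then
\[
\F(u,v)\ge-C\ln A,\qquad\mbox{where }A:=2+\|\Delta v-v+u\|_2+\|\na u-u\na v\|_1 .
\]
\end{prop}

We fix such $u$ and $v$, extend $u$ by zero, and let constants depend only on $\Om$, $m$ and $L$. Put $H:=\Hc(u)$, $V:=\G u$ and $h:=v-V$. Then
\begin{equation}\label{b}
\na u-u\na V=g+u\na h,\qquad\|g\|_1\le A,\qquad\|h\|_{W^{2,2}(\Om)}\le CA .
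\end{equation}
By Sobolev's and Trudinger's inequalities, $\|\na h\|_8\le CA$ and $\io e^{c|\na h|/A}\le C$. Therefore \eqref{young} gives
\begin{equation}\label{uh}
\io u|\na h|\le CA(1+H).
\end{equation}
The entropy $H$ is not controlled by $A$. Near the aggregate its effect in \eqref{uh} will be offset by a small weight, and elsewhere we use the next lemma.

\begin{lem}\label{epsreg}
There is $\eps_0=\eps_0(\Om)\in(0,1)$ such that for all $x\in\bom$ and $r>0$,
\[
\int_{B_{2r}(x)}u\le\eps_0\quad\mbox{implies}\quad\|u\|_{L^2(B_r(x))}\le C\big(r^{-1}+A^2\big).
\]
\end{lem}
\begin{proof}
Take $\zeta$ with $\mathbf 1_{B_r(x)}\le\zeta\le\mathbf 1_{B_{2r}(x)}$ and $|\na\zeta|\le\frac1r$, and let $N:=\|\zeta^2u\|_2$. The embedding $W^{1,1}(\Om)\hookrightarrow L^2(\Om)$ and \eqref{b} give
\[
N\le c_1\Big\{\io\zeta^2u|\na V|+\io\zeta^2u|\na h|+A+\frac{2m}r+m\Big\}.
\]
We use $\zeta^2(y)\le\zeta(y)\zeta(y')+|y-y'|/r$, then \eqref{Gbd}, and then the Hardy--Littlewood--Sobolev and H\"older inequalities, to obtain
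\[
\io\zeta^2u|\na V|\le c_2\iint\frac{(\zeta u)(y)(\zeta u)(y')}{|y-y'|}\,dy\,dy'+\frac Cr\le c_3\|\zeta u\|_{4/3}^2+\frac Cr\le c_3\eps_0N+\frac Cr .
\]
Here $c_1,c_2,c_3$ depend only on $\Om$. Moreover,
\[
\io\zeta^2u|\na h|\le\|\zeta^2u\|_{4/3}\|\na h\|_4\le CAN^{1/2}.
\]
The claim follows if $c_1c_3\eps_0\le\frac12$.
\end{proof}

We set $\delta_0:=\eps_0/4$. If the energy is negative and the entropy is large, then $u$ has a single aggregate, whose diameter is exponentially small in $H$.

\begin{lem}\label{locate}
There are $H_0,\alpha>0$ and $\kappa\in(0,\frac14)$ such that the following holds with $\rho:=e^{-\alpha H}$. If $E(u)\le0$ and $H\ge H_0$, then there is a center $x_0$ such that
\begin{equation}\label{small}
\int_{B_{2\kappa|x-x_0|}(x)}u\le\eps_0\qquad\mbox{for all }x\in\bom\mbox{ with }|x-x_0|\ge4\rho .
\end{equation}
\end{lem}
\begin{proof}
In setting (ii) the ball in \eqref{small} lies in a sector of opening at most $2\pi\kappa$. It thus carries mass at most $\kappa m$, and it suffices to take $\kappa$ small.

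In setting (i), consider any $\rho\in(0,1)$ with $4\pi L\rho^2\le\delta_0$, and suppose that
\begin{equation}\label{contra}
\int_{B_{2\rho}(x_0)}u\le4\pi-\delta_0\qquad\mbox{for all }x_0\in\pO .
\end{equation}
Let $\theta(y):=1$ if $d(y)\le\rho$, and $\theta(y):=\frac12$ otherwise. By \eqref{Gbd},
\[
G(x,y)\le\frac{\theta(y)}\pi\ln_+\frac\rho{|x-y|}+\frac1\pi\ln\frac1\rho+C .
\]
Furthermore $\theta(y)\int_{B_\rho(y)}u\le4\pi-\delta_0$ for all $y$. For $d(y)\le\rho$ this follows from \eqref{contra}, and otherwise from $\int_{B_\rho(y)}u\le4\pi+2\delta_0$, a consequence of \eqref{hyp}.

Fix $\gamma\in(0,2)$ such that $\sigma:=1-\frac{4\pi-\delta_0}{2\pi\gamma}>0$. For each $x$, inequality \eqref{young} yields
\[
\gamma\io\theta(y)u(y)\ln_+\frac\rho{|x-y|}\,dy\le\int_{B_\rho(x)}\theta u\ln_+u+C .
\]
Multiplying by $u(x)$, integrating and using Fubini's theorem, we find $c_1>0$ such that
\[
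\frac12\io uV\le(1-\sigma)H+c_1\Big(1+\ln\frac1\rho\Big).
\]
Since $E(u)\le0$, this means that $\sigma H\le c_1(1+\ln\frac1\rho)$. With $\alpha:=\frac\sigma{2c_1}$ and $\rho=e^{-\alpha H}$, this is impossible for large $H$.

So if $H_0$ is large, \eqref{contra} fails at some $x_0\in\pO$. Then $\int_{B_{2\rho}(x_0)}(u-L)_+\ge4\pi-2\delta_0$, and by \eqref{hyp} the integral of $(u-L)_+$ outside $B_{2\rho}(x_0)$ is at most $3\delta_0$. The balls in \eqref{small} do not meet $B_{2\rho}(x_0)$. Their mass is therefore at most $3\delta_0+4\pi L\kappa^2(\operatorname{diam}\Om)^2$, which does not exceed $\eps_0$ for small $\kappa$.
\end{proof}

In the next two lemmas we assume $E(u)\le0$ and $H\ge H_0$, take $x_0$ and $\rho$ from Lemma~\ref{locate}, and write $s=s(x):=|x-x_0|$.

\begin{lem}\label{outer}
We have
\begin{equation}\label{W}
\io s^{1/2}u|\na h|\le CA^2
\end{equation}
and
\begin{equation}\label{Vout}
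V(x)\le C\Big(\ln A+\ln_+\frac1{s(x)}\Big)\qquad\mbox{whenever }s(x)\ge4\rho .
\end{equation}
\end{lem}
\begin{proof}
By Lemmas~\ref{epsreg} and \ref{locate},
\begin{equation}\label{L2}
\|u\|_{L^2(B_{\kappa s(x)}(x))}\le\frac{CA^2}{s(x)}\qquad\mbox{if }s(x)\ge4\rho .
\end{equation}
Each set $\bom\cap\{r\le s\le2r\}$ with $r\ge4\rho$ is covered by a bounded number of these balls, so the integral of $s^4u^2$ over it is at most $Cr^2A^4$. Dyadic summation gives $\int_{\{s\ge4\rho\}}s^4u^2\le CA^4$. By \eqref{uh} and H\"older's inequality,
\[
\io s^{1/2}u|\na h|\le C\rho^{1/2}A(1+H)+m^{3/4}\Big(\int_{\{s\ge4\rho\}}s^4u^2\Big)^{1/8}\|\na h\|_8 .
\]
Since $\rho^{1/2}(1+H)=e^{-\alpha H/2}(1+H)\le C$, this proves \eqref{W}.

For \eqref{Vout} let $r:=\kappa s(x)A^{-2}$. By \eqref{Gbd}, we have $G(x,\cdot)\le C(1+|\ln r|)$ outside $B_r(x)$, and the $L^2$ norm of $G(x,\cdot)$ over $\Om\cap B_r(x)$ is at most $Cr(1+|\ln r|)$. Together with \eqref{L2} this gives $V(x)\le C(1+|\ln r|)$.
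\end{proof}

We now show that the mass close to $x_0$ cannot exceed $m_0$ by much.

\begin{lem}\label{poho}
The function $M(r):=\int_{\{x\in U:\,|Z(x)|<r\}}u$ satisfies
\[
M(r)\le m_0+CA^2\sqrt r\qquad\mbox{for all }r\in(0,1].
\]
\end{lem}
\begin{proof}
Let $r\le\frac12$, and let $X_0(z):=rz/\max\{r,|z|\}$ be the projection onto $\overline{B_r(0)}$. This map is monotone, and its divergence is $2$ for $|z|<r$ and $r/|z|$ for $|z|>r$. Fix a radial $\zeta\in C_0^\infty(B_{3/4}(0))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}(0)$. Put
\[
X:=\zeta X_0,\qquad\xi:=(DZ)^{-1}X(Z)\ \mbox{ in }U,\qquad\xi:=0\ \mbox{ in }\bom\setminus U .
\]
Then $\xi$ is Lipschitz and tangent to $\pO$, and
\[
|\xi|\le C\min\{r,s\}\le C\sqrt{rs},\qquad\na\cdot\xi\le(\na\cdot X_0)(Z)+Cr\quad\mbox{in }U .
\]
Multiplying the identity in \eqref{b} by $\xi$ and using \eqref{W}, we obtain
\begin{equation}\label{p1}
-\io u\,\xi\cdot\na V=\io u\,\na\cdot\xi+\io\xi\cdot(g+u\na h)\le2M(r)+\int_r^1\frac r\sigma\,dM(\sigma)+CA^2\sqrt r .
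\end{equation}

To estimate the left-hand side from below, let
\[
k(z,w):=\frac{(X(z)-X(w))\cdot(z-w)}{|z-w|^2}.
\]
Then $k=1$ on $B_r(0)\times B_r(0)$. Also $k\ge-Cr$ everywhere, because
\[
X(z)-X(w)=\zeta(z)(X_0(z)-X_0(w))+(\zeta(z)-\zeta(w))X_0(w)
\]
with $X_0$ monotone and $|X_0|\le r$. We insert \eqref{rep} into $\na V$. The contributions of $Q$ and of points $y\notin U$ are bounded on $\operatorname{supp}\xi$. With $z=Z(x)$ and $w=Z(y)$ we have $\xi(x)\cdot\na_x[\Gamma(Z(x),w)]=X(z)\cdot\na_z\Gamma(z,w)$. Symmetrizing in $x$ and $y$, and using $X(\bar w)=\overline{X(w)}$, we find
\[
-\io u\,\xi\cdot\na V\ge\frac1{4\pi}\iint_{U\times U}\big\{k(z,w)+k(z,\bar w)\big\}u(x)u(y)\,dx\,dy-Cr ,
\]
where the term $k(z,\bar w)$ is absent in setting (ii). In both settings, therefore,
\begin{equation}\label{p2}
-\io u\,\xi\cdot\na V\ge\frac2{m_0}M(r)^2-Cr .
\end{equation}

Let $N:=M-m_0$ and $S:=\sup_{0<r\le1}r^{-1/2}N(r)_+$. This number is finite because $M(r)\to0$ as $r\searrow0$. Integration by parts gives
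\[
\int_r^1\frac r\sigma\,dM(\sigma)=rN(1)-N(r)+r\int_r^1\frac{N(\sigma)}{\sigma^2}\,d\sigma\le mr-N(r)+2S\sqrt r .
\]
If $N(r)>0$, then $\frac2{m_0}M(r)^2-2M(r)\ge2N(r)$, so \eqref{p1} and \eqref{p2} imply
\[
3N(r)\le(2S+CA^2)\sqrt r .
\]
After enlarging $C$ this also holds for $r>\frac12$. Hence $3S\le2S+CA^2$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
By \eqref{FE} and $A\ge2$, it suffices to show that $E(u)\ge-C\ln A$. Since $E(u)\ge-C(1+H)$ by \eqref{Vsup}, we may assume that $E(u)\le0$ and $H\ge H_0$.

Let $r_*$ be the largest $r\in(0,1]$ with $M(r)\le m_0$. Let $u_1$ equal $u$ on $\{|Z|<r_*\}$ and zero elsewhere, and let $u_2:=u-u_1$. Then $\io u_1\le m_0$, and $u_1$ is radial in setting (ii). Lemma~\ref{HLS} therefore gives
\begin{equation}\label{split}
E(u)\ge E(u_1)-\io u_2V\ge-C-\io u_2V .
\end{equation}
Either $r_*=1$ or $M(r_*)=m_0$. In both cases Lemma~\ref{poho} implies
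\[
\int_{B_r(x_0)}u_2\le\min\{m,CA^2\sqrt r\}\qquad\mbox{for all }r>0 .
\]
Splitting the following integral at $r=A^{-4}$, we deduce that
\[
\io u_2\ln_+\frac1s=\int_0^1\Big(\int_{B_r(x_0)}u_2\Big)\frac{dr}r\le C\ln A .
\]
In view of \eqref{Vout}, this shows that $\int_{\{s\ge4\rho\}}u_2V\le C\ln A$. On the remaining set, \eqref{Vsup} gives
\[
\int_{\{s<4\rho\}}u_2V\le C(1+H)\min\{1,A^2e^{-\alpha H/2}\}.
\]
If $A^2\le e^{\alpha H/4}$, the right-hand side is bounded by a constant. Otherwise $H\le\frac8\alpha\ln A$, and it is at most $C\ln A$. Inserting these bounds into \eqref{split} completes the proof.
\end{proof}

\section{Finite-time blow-up}

To apply Proposition~\ref{main} along a solution, we must preserve \eqref{hyp}. Lemma~\ref{pers} achieves this because it involves only the power $\frac34$ of the dissipation.

\begin{prop}\label{crit}
Let $m,a,B>0$, and in setting (i) assume that $m-a|\Om|\le4\pi+\frac{\delta_0}2$. Then there is $C>0$ with the following property. If $u_0,v_0\in W^{1,\infty}(\Om)$ satisfy
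\[
u_0\ge a,\qquad v_0\ge a,\qquad\io u_0=m,\qquad\io v_0\le B,\qquad\F(u_0,v_0)\le-C,
\]
and if \eqref{0} has a generalized energy solution in $(0,T)$, then $T\le Ce^{\F(u_0,v_0)/C}$.
\end{prop}
\begin{proof}
Write $\beta=\beta_1$ and $\sigma:=\beta'(a)\delta_0/6$. Fix $L>0$ and $k\ge3$ such that $|\Om|(1-\beta(L))\le\sigma$ and $B/k\le\sigma$. Lemma~\ref{pers} provides $c_1>0$ such that for a.e.\ $t$,
\[
\io\beta(u)\ge|\Om|\beta(a)-\sigma-\Lambda(t),\qquad\Lambda(t):=c_1\int_0^t\big(1+\D^{3/4}\big).
\]
Let $T_*:=\sup\{t<\min\{T,1\}:\Lambda(t)\le\sigma\}$. By concavity,
\[
\beta(s)\le\beta(a)+\beta'(a)\big(\min\{s,L\}-a\big)+1-\beta(L)\qquad\mbox{for all }s\ge0 .
\]
For a.e.\ $t<T_*$ we thus have $\io\min\{u,L\}\ge a|\Om|-\frac{\delta_0}2$. Since $\io u=m$, condition \eqref{hyp} holds at these times.

By Lemma~\ref{signal} we have $v\ge a/e$ for $t<1$, and so $A\le C(1+\D)^{1/2}$. The function
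\[
K(t):=-\F(u_0,v_0)+\int_0^t\D
\]
is nondecreasing and locally absolutely continuous on $[0,T)$. By \eqref{energy} and Proposition~\ref{main}, there is $c_2>0$ such that $K\le c_2\ln(2+\D)$ a.e.\ in $(0,T_*)$. If $K(0)\ge c_2\ln4$, it follows that
\[
K'=\D\ge\tfrac12e^{K/c_2}\ge1\qquad\mbox{a.e.\ in }(0,T_*).
\]
Integration gives $T_*\le2c_2e^{-K(0)/c_2}$. Moreover, for $t<T_*$,
\[
\Lambda(t)\le2c_1\int_0^t\D^{-1/4}K'\le2^{5/4}c_1\int_{K(0)}^\infty e^{-s/(4c_2)}\,ds\le10c_1c_2e^{-K(0)/(4c_2)} .
\]
If $K(0)$ is large, then $T_*<1$ and $\Lambda\le\frac\sigma2$ on $(0,T_*)$. By continuity of $\Lambda$ this forces $T_*=T$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoB}]
Choose $\mu\in(m_0,m)$ with $\mu\le m_0+\frac{\delta_0}2$, put $a:=(m-\mu)/|\Om|$, and fix a center $x_0$. For small $r>0$ let $\phi_r\ge0$ be smooth, radial about $x_0$ and supported in $B_r(x_0)$, with $\io\phi_r=\mu$ and $\phi_r\le Cr^{-2}$. Set
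\[
u_0:=a+\phi_r,\qquad v_0:=\G u_0 .
\]
These functions are smooth, bounded below by $a$, of integral $m$, and radial in setting (ii). We have $\Hc(u_0)\le2\mu\ln\frac1r+C$, while \eqref{rep} shows that $G(x,y)\ge\frac4{m_0}\ln\frac1r-C$ for $x,y\in\Om\cap B_r(x_0)$. By \eqref{FE},
\[
\F(u_0,v_0)\le-2\mu\Big(\frac\mu{m_0}-1\Big)\ln\frac1r+C\to-\infty\qquad\mbox{as }r\searrow0 .
\]
For small $r$, Proposition~\ref{crit} therefore excludes generalized energy solutions in $(0,T)$. By Lemma~\ref{loc}, the classical solution must blow up at some $\tm<T$.
\end{proof}

\section{The classical Keller--Segel system}

For data satisfying \eqref{init}, problem \eqref{KS} has a unique maximal classical solution. It is positive for $t>0$, and $u$ is unbounded if $\tm<\infty$. It conserves mass and satisfies \eqref{energy} with equality, where now
\[
\D:=\io v_t^2+\io\frac{|g|^2}u ;
\]
see \cite{NSY,BBTW}. Estimate \eqref{trunc} remains valid, as does Proposition~\ref{main}, which does not refer to any evolution.

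\begin{proof}[Proof of Theorem~\ref{theoC}]
{\em Blow-up.} Since $\|g\|_1^2\le m\D$, we again have $A\le C(1+\D)^{1/2}$. For $\beta=\beta_1$, relation \eqref{Y} holds without the factor $uv$ in its last two integrals. As $s^2|\beta''(s)|$ and $s\beta'(s)^2$ are bounded, \eqref{trunc} gives
\[
Y'\ge-\|v_t\|_1-C\io\chi(v)|\na v|^2-C\Big(\io\chi'(v)^2|\na v|^2\Big)^{1/2}\D^{1/2}\ge-C(k)\big(1+\D^{3/4}\big).
\]
This is all that was needed from Lemma~\ref{pers} in Proposition~\ref{crit}. The proofs of that proposition and of Theorem~\ref{theoB} therefore apply without change.

{\em Global existence.} Let $m\le m_0$ and suppose that $\tm<\infty$. After a shift in time we may assume that the data are positive. As in Lemma~\ref{entropy}, $\int_0^{\tm}\D$ is finite and $E(u)$ is bounded.

To obtain \eqref{diffuse} we use a logarithmic functional in the spirit of Nash \cite{nash}. Let $\ell(s):=\ln(1+\frac1s)$ and $\psi(s):=(1+s)^{-2}$. Then
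\[
\ell'^2\le\ell'',\qquad s^2\ell''\le1,\qquad s|\ell'|\le1,\qquad 0\le-(1+s)\psi'=2\psi,\qquad\psi''\ge0 .
\]
Writing $\ell=\ell(u)$ and $\psi=\psi(v)$, and using Young's inequality, we compute
\begin{align*}
\frac d{dt}\io\ell\psi={}&-\io\ell''\psi|\na u|^2+\io(u\ell''\psi-2\ell'\psi')\na u\cdot\na v\\
&+\io(u\ell'\psi'-\ell\psi'')|\na v|^2+\io\ell\psi'(u-v)\\
\le{}&\ 9\io\psi|\na v|^2+2\io\ell\psi .
\end{align*}
By \eqref{trunc}, $\io\psi|\na v|^2\le m+\|v_t\|_1$ is integrable over $(0,\tm)$. Hence $\io\ell\psi$ is bounded, and so is
\[
\io\ell(u)^{1/3}\le\Big(\io\ell\psi\Big)^{1/3}\Big(\io(1+v)\Big)^{2/3}.
\]
Since $\ell(s)\to\infty$ as $s\searrow0$, there is $c>0$ with $|\{u(\cdot,t)\ge c\}|\ge\frac12|\Om|$ for all $t<\tm$. Thus $\io\min\{u,1\}$ is bounded away from zero, and the last step in the proof of Lemma~\ref{entropy} shows that $\Hc(u)$ is bounded on $(0,\tm)$.

For \eqref{KS} in the plane, bounds for $\io u\ln u$ and $\int_0^t\io v_t^2$ on $(0,\tm)$ imply that $u$ is bounded (\cite{NSY}; see also \cite[Section 3]{BBTW}). This contradicts $\tm<\infty$.
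\end{proof}

\end{document}
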